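\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\tn}{tn}
\DeclareMathOperator{\KL}{KL}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\wick}[1]{{:}#1{:}}

\title{A subpolynomial bound for the log-rank conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every $m\times n$ binary matrix of rank at most $r$ has a constant submatrix with at least $m\cdot 2^{-L}$ rows and $n\cdot 2^{-L}$ columns, where
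$$L=r^{O((\log\log r)^{-1/4})}.$$
Hence the deterministic communication complexity of a Boolean function of rank $r$ is $r^{o(1)}$. The proof uses von Neumann entropy to model the rows and columns by polynomials of low degree, together with a lower bound on the trace norm of the square of a polynomial.
\end{abstract}

\section{Introduction}

Let $c(r)$ be the largest deterministic communication complexity of a Boolean function whose matrix has real rank at most $r$. The log-rank conjecture of Lov\'asz and Saks \cite{LS} asserts that $c(r)\le(\log r)^{O(1)}$. It is equivalent to a question about submatrices. Let $\alpha(r)$ be the least number such that every binary matrix of rank at most $r$ has a constant submatrix containing at least a $2^{-\alpha(r)}$ fraction of its entries. Then $\alpha(r)\le c(r)$, while a theorem of Nisan and Wigderson \cite{NW} gives $c(r)=O(\log^2r+\alpha(r)\log r)$.

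From below, $c(r)=\Omega(\log^2 r)$ by a result of Pabbaraju \cite{Pab}, sharpening that of G\"o\"os, Pitassi and Watson \cite{GPW}. From above, Lovett \cite{Lov} proved $c(r)=O(\sqrt r\log r)$, and Sudakov and Tomon \cite{ST} removed the logarithm. An improvement of the exponent $1/2$ was recently announced in \cite{MCM}; we have not examined that argument and do not use it. We show that every positive exponent is admissible.

\begin{theorem}\label{thm:main}
There is a constant $C$ with the following property. Let $r\ge16$ and $L=r^{C(\log\log r)^{-1/4}}$. If $M\in\{0,1\}^{m\times n}$ has rank at most $r$, then $M[X\times Y]$ is constant for some $X\subset[m]$ and $Y\subset[n]$ with
$$|X|\ge \frac{m}{2^{L}}\quad\text{and}\quad |Y|\ge\frac{n}{2^{L}}.$$
\end{theorem}

It follows that $c(r)\le r^{O((\log\log r)^{-1/4})}$. By the reduction in \cite{LS}, it also follows that a graph whose adjacency matrix has rank $r$ has chromatic number at most $2^{r^{o(1)}}$. The log-rank conjecture itself remains open.

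The arguments of \cite{Lov,ST} change the density of the matrix in small steps, using discrepancy. For nonnegative integer matrices of small average, the exponent $\sqrt r$ obtained in this way is optimal \cite{HMST}. We instead decrease the factorization norm, using the fact that the entrywise square of a sign matrix is constant. For finitely supported probability measures $\mu,\nu$ on $\R^r$, let $\tn(\mu,\nu)$ be the trace norm of the matrix
$$\Big(\sqrt{\mu(a)\nu(b)}\,\ip ab\Big)_{a,b},$$
and write $\KL$ for relative entropy. Most of the paper is devoted to the following result.

\begin{theorem}\label{thm:trace}
There is a constant $C$ such that the following is true for all large $r$. Let $\mu,\nu$ be finitely supported probability measures on the unit sphere of $\R^r$. Suppose that for some $g\ge\log r$ we have $|\ip ab|=1/g$ for all $a$ and $b$ in their respective supports. Then there are probability measures $\mu',\nu'$ with
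$$\KL(\mu'\|\mu),\ \KL(\nu'\|\nu)\le r^{C(\log\log r)^{-1/4}}\quad\text{and}\quad \tn(\mu',\nu')\le 1/4.$$
\end{theorem}

The proof has two parts. First, we show that after a reweighting of relative entropy $r^{O(1/d)}$, \emph{any} measure on the sphere can be modelled by a vector $U(z)$ of power series of average degree $O(d)$. The model has the same second moments as the reweighted measure, and approximately satisfies the quadratic relations of its support. Modelling both measures gives a series $Q(z,w)=\sum_vU_v(z)U'_v(w)$ of trace norm $\tn(\mu',\nu')$, and the hypothesis forces the low degree part of $Q^2$ to be tiny. Second, we show that this can only happen if $Q$ itself has small trace norm.

Several ingredients have precedents. Reweightings of small relative entropy were connected to the log-rank conjecture by Barak, Kothari and Steurer \cite{BKS}. Our models come from the recovery map of Petz \cite{Petz}, in the rotated form of Junge, Renner, Sutter, Wilde and Winter \cite{JRSWW}. Choosing a scale at which entropy increments are stable is familiar from quantum de Finetti arguments such as \cite{BCY}. Lower bounds for products of polynomials that do not depend on the number of variables go back to Enflo, and to Beauzamy, Bombieri, Enflo and Montgomery \cite{Enflo,BBEM}; we need an analogue for the trace norm.

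\section{Trace norm}\label{sec:trace}

Logarithms are natural, implied constants are absolute, and $r$ is sufficiently large. Inner products are antilinear in the first argument.

The \emph{Fock space} $\cF$ in variables $z=(z_1,\dots,z_n)$ is the complex Hilbert space of power series with orthonormal basis $z^\alpha/\sqrt{\alpha!}$. Equivalently, $\ip pq=\E\,\overline{p(z)}q(z)$ for a standard complex Gaussian $z$, so Cauchy--Schwarz gives $\|p^2\|\ge\|p\|^2$. For a vector or matrix $p$ of series, $\|p\|^2$ is the sum of the squared norms of the entries. We write $p_{\le k}$ for the part of degree at most $k$. We often use the following standard fact.

\begin{itemize}
\item[$(*)$] The substitution $p\mapsto p(z^{(1)}+\dots+z^{(k)})$ is adjoint to the restriction $q\mapsto q(z,\dots,z)$. On polynomials of degree at most $D$, both maps have norm at most $k^{D/2}$.
\end{itemize}

For a series $Q(z,w)$, let $\|Q\|_1$ and $\|Q\|_\infty$ be the trace norm and the operator norm of its coefficient matrix in the orthonormal bases. Then
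$$|\ip QN|\le\|Q\|_1\|N\|_\infty\quad\text{and}\quad\Big\|\sum_vp_v(z)q_v(w)\Big\|_1\le\|p\|\|q\|.$$
If $Q,Q'$ have degree at most $D$ in each of $z$ and $w$, then $(*)$ gives $\|QQ'\|_p\le4^D\|Q\|_p\|Q'\|_p$ for $p=1,\infty$.

\begin{lemma}\label{lem:square}
If $Q(z,w)$ has degree at most $D\ge1$ in each of $z$ and $w$, then $\|Q^2\|_1\ge2^{-O(D^3)}\|Q\|_1^2$.
\end{lemma}

\begin{proof}
We may assume $Q\neq0$. We construct $N$ such that $N^2$ certifies the inequality.

A \emph{list} is a finite sequence of homogeneous polynomials $R(z)$ with degrees in $[1,D]$, and its \emph{mass} is $\sum\|R\|^2$. For each $R$ in a list, expand $R(z+u)-R(u)$ in the orthonormal monomials in new variables $u$. The coefficients are homogeneous polynomials in $z$ without constant term, and one of them is $R$. Let $y(z)$ be the vector of all these coefficients. By $(*)$, $\|y\|^2$ is at most $2^D$ times the mass. Write
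$$y(z+z')=y(z)+y(z')+y^\circ(z,z').$$
If a block of $y(z)$ is viewed as the polynomial $p(u)=R(z+u)-R(u)$, then the corresponding block of $y^\circ$ is $p(z'+u)-p(u)$. Hence
\begin{equation}\label{eq:closed}
y^\circ(z,\cdot)=\Lambda y(z)\quad\text{for a linear map $\Lambda$ of norm at most }2^{D/2}.
\end{equation}

Let $\pi$ be the ring homomorphism $P(\zeta)\mapsto P(y(z))$, where $\zeta$ has one variable for each coordinate of $y$. Its adjoint is $\pi^*p=\sum_\alpha\ip{y^\alpha}{p}\zeta^\alpha/\alpha!$. As the coordinates of $y$ are homogeneous, $\Sigma=\pi\pi^*$ acts on the polynomials of degree at most $D$, where
$$\ip p{\Sigma p}=\sum_{n=0}^D\frac1{n!}\big\|\ip{y^{\otimes n}}p\big\|^2.$$
This operator depends polynomially on the positive semidefinite operator $\sum RR^*$ of the list. We let $\pi$ and $\Sigma$ act on polynomials in $(z,w)$ through $z$ only.

Fix a list $\mathcal L_0$ of mass 1 containing a basis in each degree $1,\dots,D$. Then $\Sigma$ is invertible for every list containing $\mathcal L_0$. Put $K=2^{CD^2}$ with $C$ large. By compactness, there is a list $\mathcal L_1$ of mass at most $K$ for which $\mathcal L_0\cup\mathcal L_1$ minimizes $\kappa=\ip Q{\Sigma^{-1}Q}$. From now on $y,\pi,\Sigma$ refer to this union. Set
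$$N=\Sigma^{-1}Q\quad\text{and}\quad\hat N=\pi^*N,\quad\text{so that}\quad Q=\pi\hat N\quad\text{and}\quad\|\hat N\|^2=\kappa.$$
For a vector $f$ of polynomials in $z$, define
$$E(f)=\sum_{n\ge0}\frac1{n!}\big\|\ip{f\otimes y^{\otimes n}}N\big\|^2,$$
where the inner products are taken in $z$. Note that $E(1)=\kappa$ and $E(y^{\otimes n})\le D^n\kappa$.

Let $R$ be homogeneous of degree in $[1,D]$ with $\|R\|^2=K$. Multiply the members of $\mathcal L_1$ by $\sqrt{1-\delta}$ and append $\sqrt\delta R$. The derivative of $\kappa$ at $\delta=0$ is $E(y_1)-E(y_R)$, where $y_1$ and $y_R$ are the vectors built from $\mathcal L_1$ and from $R$. This derivative is nonnegative, so $E(R)\le E(y_R)\le E(y)\le D\kappa$. Summing over the degrees, we get
\begin{equation}\label{eq:opt}
E(f)\le\frac{D^2\kappa}{K}\|f\|^2\quad\text{for every scalar polynomial $f$ with }f(0)=0.
\end{equation}
Since $\|\ip fN\|^2\le E(f)$ and $E(1)=\kappa$, this also gives $\|N\|_\infty^2\le2\kappa$.

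Next, we show that
\begin{equation}\label{eq:mult}
\|\pi^*(N^2)-\hat N^2\|\le\kappa/2.
\end{equation}
By $(*)$ and the multinomial theorem,
$$\pi^*(N^2)=\sum_{\alpha,\beta,\gamma}\frac{\zeta^{\alpha+\beta+\gamma}}{\alpha!\,\beta!\,\gamma!}\big\langle y(z)^\alpha y(z')^\beta(y^\circ)^\gamma,\ N(z,w)N(z',w)\big\rangle.$$
The terms with $\gamma=0$ add up to $\hat N^2$. In the other terms, use three separate copies of $\zeta$ and two of $w$. By $(*)$, the square of the left side of (\ref{eq:mult}) is then at most $36^D\sum_{n=1}^DZ_n$, where
$$Z_n=\sum_{k,l}\frac1{k!\,l!}\Big\|\big\langle y(z)^{\otimes k}\otimes y(z')^{\otimes l}\otimes(y^\circ)^{\otimes n},\ N(z,w)N(z',w')\big\rangle\Big\|^2.$$
Every term of $(y^\circ)^{\otimes n}$ has positive degree in $z'$, and only those of degree at most $D$ contribute. Write their sum as $\sum_ef_e(z)e(z')$, where $e$ runs over orthonormal monomials. Applying the operator norm bound (\ref{eq:opt}) in $z'$ gives $Z_n\le(D^2\kappa/K)\sum_eE(f_e)$. By (\ref{eq:closed}) and $(*)$, the vector $(f_e)_e$ is the image of $y^{\otimes n}$ under a linear map of norm at most $n^{D/2}2^{nD/2}$. Thus $\sum_eE(f_e)\le n^D2^{nD}D^n\kappa$, so $Z_n\le2^{O(D^2)}\kappa^2/K$. This proves (\ref{eq:mult}) if $C$ is large.

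Now $Q^2=\pi(\hat N^2)$ and $\|\hat N^2\|\ge\kappa$. Therefore
$$\frac{\kappa^2}2\le|\ip{\hat N^2}{\pi^*(N^2)}|=|\ip{Q^2}{N^2}|\le\|Q^2\|_1\cdot4^D\cdot2\kappa.$$
Finally, $\|Q\|_1^2=\|\Sigma^{1/2}\Sigma^{-1/2}Q\|_1^2\le\kappa\tr\Sigma$, and by $(*)$,
$$\tr\Sigma=\sum_{n\le D}\frac{\|(y^{\otimes n})_{\le D}\|^2}{n!}\le\sum_{n\le D}D^D\big(2^D(K+1)\big)^n=2^{O(D^3)}.\qedhere$$
\end{proof}

We need a version for power series. Let $Q_{[k]}$ be the part of $Q$ of degree at most $k$ in each of $z$ and $w$.

\begin{corollary}\label{cor:square}
Let $k\ge1$. If $\|Q\|_1\le1$ and $\|Q_{[k]}\|_1\ge1/8$, then $\|(Q^2)_{[4k]}\|_1\ge2^{-O(k^4)}$.
\end{corollary}

\begin{proof}
Let $Q_n$ be the part of total degree $n$. Extracting it is an average of unitary operations, so does not increase the trace norm. Some $n\le2k$ satisfies $\|Q_n\|_1\ge1/(24k)$. For $0<\theta<1$, put $P=\sum_{n\le4k}\theta^nQ_n$. Then $\|P\|_1\ge\theta^{2k}/(24k)$, so Lemma \ref{lem:square} gives $\|P^2\|_1\ge2^{-O(k^3)}\theta^{4k}$. For $n\le4k$, the part of $P^2$ of total degree $n$ is $\theta^n(Q^2)_n$. Hence
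$$\|P^2\|_1\le(4k+1)\|(Q^2)_{[4k]}\|_1+2^{O(k)}\theta^{4k+1}.$$
Take $\theta=2^{-Ck^3}$ with $C$ large.
\end{proof}

\section{Entropy}\label{sec:entropy}

Fix a finite set $A$ of unit vectors in $\R^r$. A \emph{measurement} on a Hilbert space is a family of mutually orthogonal projections $(P_a)_{a\in A}$ adding up to the identity. We identify it with the tuple $T=(T_1,\dots,T_r)$, where $T_v=\sum_aa_vP_a$. As $\sum_vT_v^2=I$, the map $\xi\mapsto T\xi=(T_v\xi)_v$ is an isometry.

Let $T$ be a measurement on $\cA$, and let $\psi\in\cA\otimes\cB$ be a unit vector with a finite Schmidt decomposition $\psi=\sum_j\sqrt{p_j}\,e_j\otimes f_j$, where $p_j>0$. Call $\psi$ \emph{regular} if the span of the $e_j$ is invariant under all $T_v$. In this case, put $t^v_{jk}=\ip{e_j}{T_ve_k}$ and $w_{jk}=\sum_v|t_{jk}^v|^2$. The matrix $(w_{jk})$ is symmetric and stochastic. The \emph{rate} of $\psi$ is
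$$h=\sum_{j,k}w_{jk}\,p_j\log\frac{p_j}{p_k}\ge0.$$
For $s\in\R$, the \emph{mirror} of $T$ is the measurement $S=S(s)$ on $\cB$ given by
$$S_vf_j=\sum_k(p_j/p_k)^{is}\,t^v_{jk}f_k,$$
and extended arbitrarily to the orthogonal complement of the $f_j$. It is a measurement because it is the transpose of $T$ conjugated by a diagonal unitary. For the same reason, corresponding projections of $S$ and $T$ map $\psi$ to vectors of equal length. If $\Delta$ multiplies $e_j\otimes f_k$ by $p_j/p_k$, then $S\psi=\Delta^{1/2+is}T\psi$.

The next lemma says that if moving a tensor factor from one side to the other hardly changes the rate, then the mirror hardly uses that factor. It is a form of the recovery inequality of \cite{JRSWW}, and we prove it by the resolvent method of \cite{Petz,CV}. Let $\beta(s)=\frac\pi2\cosh^{-2}(\pi s)$, which is a probability density.

\begin{lemma}\label{lem:recovery}
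Let $T$ act on $\cA$, and let $\psi\in\cA\otimes\cR\otimes\cB$ be regular for both splittings $\cA\,|\,\cR\otimes\cB$ and $\cA\otimes\cR\,|\,\cB$. Let $h,h'$ and $S,S'$ be the respective rates and mirrors. Then
\begin{itemize}
\item[(i)] $\int\beta(s)\|S(s)\psi-S'(s)\psi\|^2\,ds\le h'-h$;
\item[(ii)] $\|S(s)\psi-S'(s)\psi\|^2=O\big(\sqrt{(h'-h)(h'+2)}\big)$ whenever $|s|\le1$.
\end{itemize}
\end{lemma}

\begin{proof}
For $\lambda>0$ and a tuple $X$ of operators on $\cA$, consider $\|X^*\psi\|^2+\lambda\|(T-X)\psi\|^2$. Extend the $e_j$ to an orthonormal basis, with $p_j=0$ for the new vectors. The expression becomes $\sum_{v,j,k}\big(p_j|x^v_{jk}|^2+\lambda p_k|t^v_{jk}-x^v_{jk}|^2\big)$. Completing the square, its minimum is
$$q(\lambda)=\sum_{j,k}w_{jk}\frac{\lambda p_jp_k}{p_j+\lambda p_k},\quad\text{attained with}\quad X\psi=\xi_\lambda:=\frac{\lambda}{\Delta+\lambda}T\psi.$$
Moreover, its value at any $X$ is at least $q(\lambda)+\lambda\|X\psi-\xi_\lambda\|^2$. Define $q'$ and $\xi'_\lambda$ similarly for $\cA\otimes\cR$. The minimizer on $\cA$ is a competitor on $\cA\otimes\cR$, so $\lambda\|\xi_\lambda-\xi_\lambda'\|^2\le q(\lambda)-q'(\lambda)$. Direct integration gives $\int_0^xq(\lambda)\,d\lambda/\lambda=\log x-h+o(1)$ as $x\to\infty$. Hence
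$$\int_0^\infty\|\xi_\lambda-\xi'_\lambda\|^2\,d\lambda\le h'-h.$$
On the other hand, $T\psi-\xi_\lambda=\frac\Delta{\Delta+\lambda}T\psi$, so
$$\int_0^\infty\lambda^{1/2+is}(T\psi-\xi_\lambda)\frac{d\lambda}\lambda=\frac\pi{\cosh\pi s}S(s)\psi,$$
and likewise for $S'$. Plancherel's theorem in the variable $\log\lambda$ now gives (i).

For (ii), we use $|e^{ix}-1|^2\le2|x|$ and $p_j\log(p_k/p_j)\le p_k$ to get
$$\|S(s)\psi-S(s')\psi\|^2\le2|s-s'|\sum_{j,k}w_{jk}p_j\Big|\log\frac{p_j}{p_k}\Big|\le2|s-s'|(h+2),$$
and similarly for $S'$. For $0<\delta\le1$, part (i) provides an $s'$ with $|s-s'|\le\delta$ at which the squared error is $O((h'-h)/\delta)$. So the squared error at $s$ is $O(\delta(h'+2)+(h'-h)/\delta)$, and we optimize $\delta$.
\end{proof}

From now on $\cF$ is the Fock space in $r$ variables, and we call a copy of it a \emph{mode}. The operator $\cN$ multiplies each homogeneous polynomial by its degree. For $x\in\R^r$, define the unitary operator
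$$W(x)p(z)=e^{\ip xz-|x|^2/2}\,p(z-x),\quad\text{and let}\quad\Phi_t(a)=W(\sqrt t\,a)1.$$
For unit vectors $a,b$ we have $\ip{\Phi_t(a)}{\Phi_t(b)}=e^{t(\ip ab-1)}$, and the mean of $\cN$ in $\Phi_t(a)$ is $t$. Given two modes with variables $z,z'$, the variables $z\cos\theta+z'\sin\theta$ and $-z\sin\theta+z'\cos\theta$ split their tensor product into two other modes. The operators $W(x)\otimes W(x')$ and $e^{i\phi\cN}$ factor over every such splitting.

We write $H(\rho)=-\tr\rho\log\rho$ for von Neumann entropy, and use the following standard facts \cite{Hol}.
\begin{itemize}
\item Reduced states satisfy $|H(\cA\otimes\cR)-H(\cA)|\le H(\cR)$. The two reduced states of a unit vector have equal entropy.
\item A state on one mode in which $\cN$ has mean at most $n$, where $n\ge1$, has entropy at most $n\log(e(1+r/n))\le2n\log r$.
\item (Holevo's bound.) If a random unit vector $\Psi$ is measured, then the mutual information between $\Psi$ and the outcome is at most $H(\E\Psi\Psi^*)$.
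\end{itemize}

An \emph{ensemble} is a random pair $(a,\Psi)$ on a finite probability space, where $a\in A$ and $\Psi\in\cB$ is a unit vector. We associate with it the vector $\psi=\sum_\omega\sqrt{\mathbb P(\omega)}\,e_\omega\otimes\Psi_\omega$ and the measurement $T_ve_\omega=(a_\omega)_ve_\omega$ on the span $\cA$ of the orthonormal vectors $e_\omega$. Then $\|Z\psi\|^2=\E\|Z\Psi\|^2$ for operators $Z$ on $\cB$. The \emph{$\tau$-extension} of the ensemble replaces $\Psi$ by $\Psi^\tau=\Psi\otimes\Phi_\tau(a)$.

\begin{lemma}\label{lem:small}
Consider an ensemble in $\cR\otimes\cB$ whose vectors are finite sums of product vectors, and let $H(\cR)$ be the entropy of its reduced state on $\cR$. For $\tau>0$, its $\tau$-extension is regular whichever side $\cR$ is put on. Fix $|s|\le1$. Let $S_\tau$ be the mirror of the extension, and $S'_\tau$ the mirror when $\cR$ is joined to $\cA$, so that $S'_\tau$ acts trivially on $\cR$. Then for $\ell\ge1$,
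$$\frac1\ell\int_0^\ell\E\|S_\tau\Psi^\tau-S'_\tau\Psi^\tau\|^2\,d\tau=O\left(\sqrt{\frac{H(\cR)\log r}{\ell}}\right).$$
\end{lemma}

\begin{proof}
Let $\rho_\tau$ be the reduced state of the extension on $\cA$, and put $\mathcal T\rho=\sum_vT_v\rho T_v$. By the formula for $\ip{\Phi_\tau(a)}{\Phi_\tau(b)}$,
$$\rho_\tau=e^{-\tau}\sum_{n\ge0}\frac{\tau^n}{n!}\mathcal T^n\rho_0.$$
So for $\tau>0$, the range of $\rho_\tau$ is the smallest invariant subspace containing the range of $\rho_0$, and it is finite dimensional. This gives regularity. It also shows that $H(\rho_\tau)$ is continuous for $\tau\ge0$ and smooth for $\tau>0$, with derivative
\begin{equation}\label{eq:rate}
\frac{d}{d\tau}H(\rho_\tau)=-\tr\big((\mathcal T\rho_\tau-\rho_\tau)\log\rho_\tau\big)=h_\tau,
\end{equation}
the rate of the extension. The same holds for the reduced state $\rho'_\tau$ on $\cA\otimes\cR$, with rate $h'_\tau$.

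As $|H(\rho'_\tau)-H(\rho_\tau)|\le H(\cR)$, we get $\int_0^\ell(h'_\tau-h_\tau)\,d\tau\le2H(\cR)$. Also, $\int_0^\ell h'_\tau\,d\tau=H(\rho'_\ell)-H(\rho'_0)$ is at most the entropy of the added mode, which is at most $2\ell\log r$. Now apply Lemma \ref{lem:recovery}(ii) and Cauchy--Schwarz.
\end{proof}

\section{Polynomial models}\label{sec:models}

Fix a probability measure $\mu$ with support $A$, and an integer $2\le d\le\log\log r$. Let $h(t)$ and $S^t=S^t(s)$ be the rate and the mirror of the ensemble $(a,\Phi_t(a))$, where $a\sim\mu$. Our model will be the unit vector
$$U^t_a=W(\sqrt t\,a)^{-1}S^t\Phi_t(a)\in\cF^r$$
for suitable $t$, $s$ and $a$. Write $\overline{\deg}\,U=\ip U{\cN U}$ for the average degree of a unit vector $U$. First, we choose $t$ and $s$.

\begin{lemma}\label{lem:scale}
There are $t\in[r^{1/d},r^{2/d}]$ and $s\in[-1,1]$ such that
\begin{itemize}
\item[(i)] $\E\,\overline{\deg}\,U^t_a\le5d$;
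\item[(ii)] for every $0<\tau\le t/\log^9r$, the mirror $\bar S$ of the $\tau$-extension of $(a,\Phi_t(a))$ satisfies
$$\E\big\|\bar S\big(\Phi_t(a)\otimes\Phi_\tau(a)\big)-\big(S^t\Phi_t(a)\big)\otimes\Phi_\tau(a)\big\|^2\le\log^{-3}r.$$
\end{itemize}
\end{lemma}

\begin{proof}
The ensemble $(a,\Phi_t(a))$ is the $t$-extension of a trivial one. By (\ref{eq:rate}), $h$ is smooth and $\int_0^1h\le2\log r$.

Apply Lemma \ref{lem:recovery} to the ensemble $\Phi_{t-\tau}(a)\otimes\Phi_\tau(a)$, with the second mode as $\cR$. Rotating the two modes turns this ensemble into $\Phi_t(a)\otimes1$, so the first rate is $h(t)$. The second rate is $h(t-\tau)$, with mirror $S^{t-\tau}$. In particular $h$ is nonincreasing, and so $0\le h\le2\log r$ on $[1,\infty)$.

After undoing the operators $W$, the two vectors compared in Lemma \ref{lem:recovery} are
$$U_a^t\big(\sqrt{1-\tau/t}\,z+\sqrt{\tau/t}\,z'\big)\quad\text{and}\quad U_a^{t-\tau}(z).$$
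The second one does not involve $z'$. Writing $U^t_{a,j}$ for the part of degree $j$, we obtain
$$\int\beta(s)\,\E\sum_j\big(1-(1-\tau/t)^j\big)\|U^t_{a,j}\|^2\,ds\le h(t-\tau)-h(t).$$
Divide by $\tau/t$ and let $\tau\to0$. By Fatou's lemma, $\int\beta(s)\,\E\,\overline{\deg}\,U_a^t\,ds\le-t\dot h(t)$, where $\dot h=dh/dt$.

Put $\lambda=\log^9r$. The function $-t\dot h(t)+\lambda\big(h(t)-h(t+t/\lambda)\big)$ is nonnegative, and its integral with respect to $\log t$ over $t\ge1$ is at most $4\log r$. So it is at most $4d$ for some $t\in[r^{1/d},r^{2/d}]$. As $[-1,1]$ has $\beta$-measure more than $0.99$, some $s$ in this interval satisfies (i). By Lemma \ref{lem:recovery}(ii), the left side of (ii) is $O(\sqrt{d\log r/\lambda})$.
\end{proof}

Fix these $t$ and $s$, write $U_a=U_a^t$, and let $D=\lfloor\log^{1/4}r\rfloor$. Note that $2^D$ exceeds every fixed power of $\log r$, while $2^{O(D^2)}\le t$.

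Next, we show that a mirror approximately commutes with multiplication by a polynomial of low degree, even one that depends on $a$. By Lemma \ref{lem:small}, a mirror nearly commutes with every unitary operator on a mode of small entropy. The idea is to build the multiplication from such operators by finite differences. We use three modes, with variables $z,z',z''$, and let $\Pi$ be the projection onto polynomials of degree at most $D$.

\begin{lemma}\label{lem:commute}
Let $f(z)$ be a random homogeneous polynomial with real coefficients, norm 1 and degree at most $D$, defined together with $a\sim\mu$ on a finite probability space. Then there are $\tau>0$ and a measurement $\tilde S$ on the three modes with the following property. Put
$$W_a=W(\sqrt t\,a)\otimes I\otimes W(\sqrt\tau\,a),\qquad S_a=W_a^{-1}\tilde SW_a,\qquad V_a=S_a1.$$
Then
$$\E\|V_a-U_a\|^2=O(\log^{-3}r)\quad\text{and}\quad\E\|\Pi(S_af-fV_a)\|^2\le4^{-D}.$$
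\end{lemma}

\begin{proof}
We recall the Gaussian form of Fock space \cite{Jan}. The commuting operators $q_v=z_v+\partial/\partial z_v$ and $q'_v=z'_v+\partial/\partial z'_v$ identify the first two modes with the $L^2$ space of a standard real Gaussian vector $(q,q')$. A polynomial $p(z,z')$ corresponds to its Wick polynomial $\wick{p(q,q')}$, and $\ip u{\cN u}=\E|\nabla u|^2$.

Let $j=\deg f$ and $F=\wick{f(q)}$. As a multiplication operator, $F$ is $f(z+\partial/\partial z)$ with all derivatives moved to the right. Let $\phi$ be an independent uniformly random multiple of $2\pi/(2D+1)$ in $[0,2\pi)$, and put $\Gamma=e^{i\phi\cN}$. The terms of $\Gamma F\Gamma^{-1}$ containing $m$ derivatives carry the factor $e^{i(j-2m)\phi}$. Hence
\begin{equation}\label{eq:fourier}
\E_\phi\,e^{-ij\phi}\,\Gamma F\Gamma^{-1}\ \text{ is multiplication by }f(z).
\end{equation}

Let $\sigma=2^{-50D}$ and $\eta=2^{-5D}$. The polynomial $x\mapsto f(xz+z')$ has leading coefficient $f(z)$. Taking its $j$-th finite difference gives
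$$F=\sum_{l=0}^DF_l,\quad\text{where}\quad F_l=\frac{(-1)^{j-l}}{j!\,\sigma^j}\binom jl\,\wick{f(l\sigma q+q')}.$$
The operator $F_l$ acts only on the mode $\cR_l$ with variable $(l\sigma z+z')/\sqrt{1+l^2\sigma^2}$. The partial sums $F_{<l}=F_0+\dots+F_{l-1}$ have $L^2$ norm $O(\sigma^{-D})$.

Define an ensemble on the first two modes as follows. With probability $1/2$, choose $a\sim\mu$ and take $\Phi_t(a)\otimes1$; call this the \emph{plain} case. Otherwise, choose $(a,f,\phi)$ and a uniformly random $l\in\{0,\dots,D+1\}$, and take
$$\Psi_l=\big(W(\sqrt t\,a)\otimes I\big)\,\Gamma e^{i\eta F_{<l}}1.$$
To meet the finiteness assumption of Lemma \ref{lem:small}, replace $e^{i\eta F_{<l}}1$ by its normalized truncation to a very high degree. This does not increase the mean of $\cN$, and it moves each vector by an arbitrarily small amount. Below we only apply isometries to these vectors, so we may ignore the resulting errors.

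The mean of $\cN$ in $e^{i\eta F_{<l}}1$ is at most $\eta^2\E|\nabla F_{<l}|^2=O(D\sigma^{-2D})$. On each of the modes $\cR_0,\dots,\cR_D$, the operator $W(\sqrt t\,a)\otimes I$ acts as $W(x)$ with $|x|^2\le tD^2\sigma^2$. Since $W(x)^{-1}\partial_vW(x)=\partial_v+x_v$ and $t\ge\sigma^{-2D-2}$, the mean of $\cN$ on each of these modes is $O(tD^2\sigma^2)$. Thus
$$H(\cR_l)=O(tD^2\sigma^2\log r).$$

Apply Lemma \ref{lem:small} with $\ell=t/\log^9r$ to each $\cR_l$. Apply it once more to the ensemble with an extra factor $\cR=\mathbb C^2$, whose basis vectors record whether we are in the plain case. In each of these $D+2$ applications the bound is at most $2^{-49D}$. So there is a $\tau\in(0,\ell]$ at which all $D+2$ integrands are at most $2^{-48D}$. Let $\tilde S$ be the mirror of the $\tau$-extension of our ensemble.

Consider the last application. When $\mathbb C^2$ is joined to $\cA$, it carries no new information and the mirror is $\tilde S$. When it is on the other side, the Schmidt decomposition splits according to the two cases, and in the plain case the mirror is $\bar S$ from Lemma \ref{lem:scale}(ii). That lemma now gives $\E\|V_a-U_a\|^2=O(\log^{-3}r)$.

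For the second inequality, write $\|\cdot\|_{L^2}$ for the root mean square over $(a,f,\phi)$. We have
$$\Psi_{l+1}^\tau=Y_l\Psi^\tau_l,\quad\text{where}\quad Y_l=W_a\Gamma e^{i\eta F_l}\Gamma^{-1}W_a^{-1}$$
is a unitary operator acting only on $\cR_l$. It commutes with the mirror that acts trivially on $\cR_l$. Each value of $l$ occurs with probability $1/(2D+4)$, so comparing $\tilde S$ with that mirror on both vectors gives
$$\|\tilde S\Psi^\tau_{l+1}-Y_l\tilde S\Psi_l^\tau\|_{L^2}\le2\sqrt{2D+4}\cdot2^{-24D}.$$
Put $F^\phi=\Gamma F\Gamma^{-1}$. Chaining these estimates over $l=0,\dots,D$, we get
\begin{equation}\label{eq:exp}
\big\|S_ae^{i\eta F^\phi}1-e^{i\eta F^\phi}V_a\big\|_{L^2}\le2^{-23D}.
\end{equation}

It remains to linearize. By Gaussian hypercontractivity \cite{Jan}, $\|\xi\|_6\le5^{D/2}\|\xi\|_2$ for polynomials $\xi$ of degree at most $D$. For such $\xi$, H\"older's inequality gives
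$$\|(e^{\pm i\eta F}-1\mp i\eta F)\xi\|\le\eta^2\|F\|_6^2\|\xi\|_6\le\eta^212^D\|\xi\|.$$
Taking adjoints, $\Pi(e^{i\eta F}-1-i\eta F)$ has norm at most $\eta^212^D$. The same bounds hold for $F^\phi$, as $\Gamma$ commutes with $\Pi$. Since $S_a1=V_a$, inequality (\ref{eq:exp}) yields
$$\|\Pi(S_aF^\phi1-F^\phi V_a)\|_{L^2}\le2^{-23D}/\eta+2\eta\,12^D\le2^{-D}.$$
Averaging over $\phi$ as in (\ref{eq:fourier}) finishes the proof.
\end{proof}

We now apply Lemma \ref{lem:commute} to the coordinates of the model itself. Below, $U\otimes U$ is the matrix of products $U_v(z)U_{v'}(z)$.

\begin{lemma}\label{lem:model}
Let $k\le\log\log r$. There are a probability measure $\mu'$ on $A$ and elements $\xi_b,\chi_b\in\cF$, $b\in A$, such that $U=\sum_bb\,\xi_b$ and $G=\sum_b(b\otimes b)\,\chi_b$ satisfy the following.
\begin{itemize}
\item[(i)] $\KL(\mu'\|\mu)\le r^{3/d}$, and the $\xi_b$ are orthogonal with $\|\xi_b\|^2=\mu'(b)$.
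\item[(ii)] $\overline{\deg}\,U\le20d$.
\item[(iii)] $\sum_b\chi_b=1$, $\|G\|\le1$ and $\|(U\otimes U)_{\le k}-G\|\le\log^{-1/10}r$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $(P_b)$ be the projections of $S^t$. For $a\in A$, define
$$\xi_{a,b}=W(\sqrt t\,a)^{-1}P_b\Phi_t(a)\quad\text{and}\quad\mu_a(b)=\|\xi_{a,b}\|^2.$$
Then $U_a=\sum_bb\,\xi_{a,b}$, and the terms are orthogonal. A mirror has the same outcome probabilities as the original measurement, so $\E\mu_a=\mu$. By Holevo's bound, $\E\KL(\mu_a\|\mu)\le2t\log r$.

Let $u_a=(U_a)_{\le D}$. Split each coordinate of $u_a$ by degree, and into the real and imaginary parts of its coefficients. This gives $2(D+1)$ real homogeneous pieces per coordinate, and the squared norms of all pieces add up to at most 1. Given $a$, let $f$ be a normalized piece, chosen with probability equal to its squared norm; with the remaining probability let $f=1$. Apply Lemma \ref{lem:commute}. The map $p\mapsto\Pi(S_ap-pV_a)$ is linear, so by Cauchy--Schwarz,
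\begin{equation}\label{eq:vector}
\E\|\Pi(S_au_a-V_a\otimes u_a)\|^2\le2(D+1)4^{-D}.
\end{equation}

Let $\Pi_k$ be the projection onto polynomials in $z$ alone of degree at most $k$. Let $(\tilde P_b)$ be the projections of $\tilde S$, and put $\chi_{a,b}=\Pi_kW_a^{-1}\tilde P_bW_a1$. Then $\sum_b\chi_{a,b}=1$, and
$$G_a:=\sum_b(b\otimes b)\chi_{a,b}=\Pi_kS_aS_a1=\Pi_kS_aV_a$$
has norm at most 1. We pass from $G_a$ to $(U_a\otimes U_a)_{\le k}$ in three steps, measuring errors in root mean square over $a$.

First, replace $V_a$ by $u_a$. As $S_a$ is an isometry, Lemma \ref{lem:commute} and Lemma \ref{lem:scale}(i) bound the error by $O(\log^{-3/2}r)+\sqrt{5d/D}$. Second, replace $\Pi_kS_au_a$ by $\Pi_k(V_a\otimes u_a)=\Pi_k(V_a\otimes U_a)$, using (\ref{eq:vector}) and $k\le D$. Third, replace $V_a$ by $U_a$; by $(*)$ the error is $O(2^{k/2}\log^{-3/2}r)$. Altogether, the error is at most $\log^{-1/9}r$.

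By Markov's inequality, there is an $a$ for which $\KL(\mu_a\|\mu)$, $\overline{\deg}\,U_a$ and the squared error are all at most four times their means. Take $\mu'=\mu_a$, $\xi_b=\xi_{a,b}$ and $\chi_b=\chi_{a,b}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:trace}]
Let $d=\lfloor c(\log\log r)^{1/4}\rfloor$, where $c>0$ is a small constant, and let $k_0=8000d$ and $k=4k_0$. Apply Lemma \ref{lem:model} to $\mu$, obtaining $\mu',\xi_a,\chi_a,U,G$, and to $\nu$, obtaining $\nu',\xi'_b,\chi'_b,U',G'$. The relative entropies are at most $r^{3/d}$, as required. Consider
$$Q(z,w)=\sum_vU_v(z)U'_v(w)=\sum_{a,b}\ip ab\,\xi_a(z)\xi'_b(w).$$
By (i), $\|Q\|_1=\tn(\mu',\nu')$. Also $\|Q\|_1\le\|U\|\|U'\|=1$.

Suppose that $\|Q\|_1>1/4$. By (ii), the parts of $U$ and $U'$ of degree larger than $k_0$ have norm at most $1/20$. So $\|Q_{[k_0]}\|_1\ge1/8$, and Corollary \ref{cor:square} gives
$$\|(Q^2)_{[k]}\|_1\ge2^{-O(d^4)}.$$
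On the other hand, $(Q^2)_{[k]}=\sum_{v,v'}(U_vU_{v'})_{\le k}(z)\,(U'_vU'_{v'})_{\le k}(w)$. By (iii), this differs in trace norm by at most $3\log^{-1/10}r$ from
$$\sum_{v,v'}G_{vv'}(z)G'_{vv'}(w)=\sum_{a,b}\ip ab^2\chi_a(z)\chi'_b(w)=g^{-2}.$$
Hence $2^{-O(d^4)}\le4\log^{-1/10}r$, which is false if $c$ is small enough.
\end{proof}

\section{Log-rank conjecture}

For a real matrix $M$, let $\gamma_2(M)$ be the minimum of $\max_i|x_i|\cdot\max_j|y_j|$ over all factorizations $M_{ij}=\ip{x_i}{y_j}$. The vectors can be taken in dimension $\rank(M)$. A sign matrix satisfies $1\le\gamma_2(M)\le\sqrt{\rank(M)}$, see \cite{LMSS}. Rescaling and adding two coordinates, we can therefore write
\begin{equation}\label{eq:factor}
M_{ij}=g\ip{a_i}{b_j},\quad\text{with }g=\gamma_2(M)\text{ and unit vectors }a_i,b_j\in\R^{\rank(M)+2}.
\end{equation}
Let $L_0(r)$ be the bound on the relative entropies in Theorem \ref{thm:trace}.

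\begin{lemma}\label{lem:halve}
Let $M$ be a sign matrix with $\rank(M)\le r-2$ and $\gamma_2(M)\ge\log r$. Then $M$ has a submatrix $M'$, containing at least a $\frac14e^{-2L_0(r)}$ fraction of the rows and of the columns, such that $\gamma_2(M')\le\gamma_2(M)/2$.
\end{lemma}

\begin{proof}
Use (\ref{eq:factor}), and let $\mu$ and $\nu$ be the distributions of $a_i$ and $b_j$ for uniformly random $i$ and $j$. Take $\mu',\nu'$ from Theorem \ref{thm:trace}. The singular value decomposition of the matrix defining $\tn(\mu',\nu')$ gives vectors $x_a,y_b$, indexed by the supports of $\mu'$ and $\nu'$, such that
$$\ip{x_a}{y_b}=g\ip ab\quad\text{and}\quad\E_{\mu'}|x_a|^2=\E_{\nu'}|y_b|^2\le g/4.$$
The set $A'=\{a:|x_a|^2\le g/2\}$ has $\mu'(A')\ge1/2$. Since $\KL(\mu'\|\mu)\ge\mu'(A')\log(1/\mu(A'))-\log2$, we get $\mu(A')\ge\frac14e^{-2L_0(r)}$. Define $B'$ similarly, and keep the rows with $a_i\in A'$ and the columns with $b_j\in B'$.
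\end{proof}

Once the factorization norm is small, we can finish as in Lovett's proof \cite{Lov}, in the form given by Rothvo\ss{} \cite{Rot}. We need a lemma of Gavinsky and Lovett \cite{GL}: if a binary matrix has rank at most $r$ and at most a $1/(8r)$ fraction of its entries are 1, then it has an all-0 submatrix containing at least a quarter of the rows and of the columns. This is \cite[Lemma 4.1]{ST} for square matrices, and the general case follows by duplicating rows and columns.

\begin{lemma}\label{lem:finish}
An $m\times n$ sign matrix $M$ of rank at most $r$ has a constant submatrix with at least $2^{-O(\gamma_2(M)\log r)}mn$ entries.
\end{lemma}

\begin{proof}
We may assume that at least half of the entries are $1$. Use (\ref{eq:factor}) and put $k=\lceil2g\log(32(r+1))\rceil$. Choose $k$ independent uniformly random half-spaces through the origin, and keep the rows and columns whose vectors lie in all of them. An entry equal to $\pm1$ survives with probability $p_\pm^k$, where
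$$p_\pm=\frac14\pm\frac{\arcsin(1/g)}{2\pi},\quad\text{so}\quad\frac{p_-}{p_+}\le1-\frac1{2g}.$$
If $n_\pm$ count the surviving entries of each sign, then $\E(n_+-8(r+1)n_-)\ge4^{-k-1}mn$. Hence some submatrix has at least $4^{-k-1}mn$ entries, of which at most a $1/(8(r+1))$ fraction are $-1$. The indicator matrix of these entries has rank at most $r+1$, so the lemma of Gavinsky and Lovett applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The matrix $M$ has at most $2^r$ distinct rows and at most $2^r$ distinct columns, so bounded values of $r$ are handled by increasing $C$. Let $r$ be large, and replace the 0 entries by $-1$. The resulting sign matrix has rank at most $r+1$ and factorization norm at most $\sqrt{r+1}$.

Apply Lemma \ref{lem:halve}, with $r+3$ in place of $r$, until the factorization norm drops below $\log(r+3)$. This takes $O(\log r)$ steps. Then apply Lemma \ref{lem:finish}. We obtain a constant submatrix containing a $2^{-L}$ fraction of all entries, and hence of the rows and of the columns, where
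$$L=O\big(L_0(r+3)\log r+\log^2r\big)=r^{O((\log\log r)^{-1/4})}.\qedhere$$
\end{proof}

We end by noting what separates this argument from the conjecture. A polylogarithmic bound would require $d$ of order $\log r/\log\log r$. However, Corollary \ref{cor:square} needs the model to be accurate to within $2^{-O(d^4)}$, while truncating it at degree $D$ only gives accuracy $O(\sqrt{d/D})$, and Lemma \ref{lem:commute} needs $t\ge2^{\Omega(D^2)}$. We do not know how to avoid these losses.

\end{document}
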